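\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\p{\partial}
\def\e{\varepsilon}

\begin{document}
\title[A supercritical equation in generic domains]{Infinitely many solutions for a supercritical elliptic equation in generic exterior and non-contractible domains}
\author{Claude}
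\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
\begin{equation*}
-\Delta u=u^p,\;\; u>0 \;\;\mbox{in $\Omega\subset\R^N$},\quad u=0\;\;\mbox{on $\p\Omega$},
\end{equation*}
with fast decay at infinity if $\Omega$ is an exterior domain. For $N\geq5$ there is $\e_N>0$, depending only on $N$, with the following property. If $\frac{N+2}{N-2}<p<\frac{N+2}{N-2}+\e_N$, then the problem has infinitely many solutions for an open and dense set of non-contractible domains, in particular outside a generic obstacle. The exponent is fixed before the domain, and no symmetry, convexity or smallness is assumed. The solutions are long chains of bubbles which follow a closed geodesic of $\overline\Omega$, of any Morse index. The proof includes a bumpy theorem for geodesics with an obstacle.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with classical solutions of
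\begin{equation}\label{1.1}
-\Delta u=u^p,\;\; u>0\;\;\mbox{in $\Omega$},\quad u=0\;\;\mbox{on $\p\Omega$},
\end{equation}
for $p>p_s:=\frac{N+2}{N-2}$. A {\sl domain} is a connected open subset of $\R^N$ with nonempty, compact and smooth boundary, so it is either bounded or exterior. Two domains are close if one boundary is a $C^\infty$-small normal graph over the other. In an exterior domain we always require the {\sl fast decay}
\begin{equation}\label{1.2}
u(x)=O\big(|x|^{2-N}\big)\quad\mbox{as }|x|\to\infty .
\end{equation}

\smallskip
Outside a ball the existence question is settled. Guo, Huang and Ye \cite{GHY} proved, for a more general weighted equation, that there is no positive solution for $p\leq p_s$, whatever its behavior at infinity, while a radial fast decay solution exists for $p>p_s$. Outside a general obstacle, solutions with the slow decay $|x|^{-2/(p-1)}$ exist for all $p>p_s$ \cite{DDM,DDMW}. Much less is known under \eqref{1.2}. D\'avila, del Pino, Musso and Wei \cite{DDMW} found a solution when $p-p_s$ is small, depending on the obstacle. Cowan \cite{Co} treated perturbations of a ball for non-resonant $p$. Recently Gladiali and Grossi \cite{GG} obtained a solution for all $p>p_s$ outside certain bodies of revolution, including prolate ellipsoids.

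\smallskip
The situation in bounded domains is similar. For $p=p_s$, Bahri and Coron \cite{BC} showed that nontrivial $\Z_2$-homology produces a solution. Rabinowitz asked whether topology has the same effect for $p>p_s$, see \cite{Br}. Passaseo \cite{Pa} gave a counterexample for $N\geq4$ and $p\geq\frac{N+1}{N-3}$. In the positive results, such as \cite{DFM,DMP,DW,WY}, either the exponent is chosen in terms of the domain, or the domain is symmetric or has a small hole. Both lines of work lead to one question:
$$\mbox{For a {\sl fixed} $p>p_s$, is \eqref{1.1} solvable in a {\sl general} non-contractible domain?}\leqno{(*)}$$

We show that the answer is positive for generic domains, in an interval of exponents which depends only on the dimension.

\begin{thm}\label{t1}
For every $N\geq5$ there is $\e_N>0$ with the following property. Let $p_s<p<p_s+\e_N$. For all $\Omega$ in an open and dense subset of the set of non-contractible domains, \eqref{1.1} has a sequence of solutions $u_k$ with $\int_\Omega u_k^{p+1}\to\infty$.
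\end{thm}

An exterior domain is never contractible. Hence a generic obstacle carries infinitely many fast decay solutions.

\smallskip
The solutions concentrate on closed geodesics of $\overline\Omega$. These are closed, locally shortest curves, which may run partly along $\p\Omega$ and partly through $\Omega$. We prove in Section 2 that a dense set of non-contractible domains has a simple nondegenerate one. Theorem \ref{t1} then follows from the next result, where
$$\sigma:=N-2-\frac4{p-1}\in(0,1).$$

\begin{thm}\label{t2}
Let $N\geq5$ and $p_s<p<p_s+\e_N$. Suppose that $\overline\Omega$ has a simple nondegenerate closed geodesic $c$. Then \eqref{1.1} has a solution $u_k$ for each large integer $k$, and $k^{\sigma-1}u_k^{p+1}dx$ converges weakly to a positive multiple of arclength on $c$. Moreover, every domain close to $\Omega$ has a sequence of solutions with unbounded energy.
\end{thm}

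For centrally symmetric obstacles no genericity is needed.

\begin{thm}\label{t3}
Let $N\geq5$ and $p_s<p<p_s+\e_N$. If $\Omega=-\Omega$ and $0\notin\overline\Omega$, then \eqref{1.1} has a sequence of solutions with unbounded energy.
\end{thm}

The solution $u_k$ is a closed chain of $k$ bubbles. Neighboring bubbles attract each other. This fixes their sizes and puts the chain under tension, and the boundary repels the chain and holds it in place. The scale of each bubble is set by its neighbors and not by $\Omega$, which is why $\e_N$ is universal.

\smallskip
The main difficulty is that $p$ is fixed. The error of the bubble expansion does not tend to zero as $k\to\infty$, whereas the force due to curvature is of order $1/k$. We compare the chain with its reflection through each bubble, and find that the error in the force is only a small multiple of $1/k$. We then extend this error as a Lipschitz function to all polygons and apply a linking argument.

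\smallskip
Several ideas come from earlier work. The number of bubbles is used as a large parameter by Wei and Yan \cite{WY}. Lattices of bubbles are built in \cite{LWX}, and rings of spikes without symmetry in \cite{DWY}. The splitting into inner and outer problems follows the gluing method, see for instance \cite{DKW}. The role of boundary geodesics in \eqref{1.1} was discovered by del Pino, Musso and Pacard \cite{DMP}, for $p$ tending to $\frac{N+1}{N-3}$. Section 2 is an analogue, for curves that may leave the boundary and branch, of the bumpy theorems in \cite{An,Ra,ST}.

\section{Closed geodesics of generic domains}

From now on $m:=N-2\geq3$ and $\T:=\R/\Z$. Fix a smooth function $d$ on $\R^N$ which equals the signed distance near $\p\Omega$ and is locally constant far from it, with $\Omega=\{d>0\}$, $\p\Omega=\{d=0\}$ and $|\nabla d|\leq1$. We write $d_-=\max(-d,0)$.

A {\sl closed geodesic} is a nonconstant loop $c\in W^{2,\infty}(\T;\overline\Omega)$ such that
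$$c''=-\lambda\nabla d(c),\quad\lambda\geq0,\quad\lambda=0\;\mbox{ outside }\Sigma:=\{s:\;c(s)\in\p\Omega\}.$$
Its speed is constant, and $\lambda=D^2d(c',c')$ a.e.\ on $\Sigma$. Closed geodesics are exactly the locally shortest loops of constant nonzero speed \cite{Ca2}. We call $c$ {\sl nondegenerate} if the following hold: $\Sigma$ is $\T$ or a finite union of closed intervals of positive length; $\lambda>0$ a.e.\ on $\Sigma$; and the kernel of
$$\cQ(Y):=\int_\T|Y'|^2-\lambda D^2d(Y,Y)\quad\mbox{on }\;\cX:=\{Y\in H^1(\T;\R^N):\;Y\cdot\nabla d(c)=0\mbox{ on }\Sigma\}$$
is $\R c'$. For $Y\in\cX$ and a scalar function $\phi$, direct calculation gives
\begin{equation}\label{2.1}
\cQ(Y,\phi c')=\int_\T\phi'\,Y'\cdot c',\qquad Y'\cdot c'=(Y\cdot c')'.
\end{equation}

We use two known results.
\begin{itemize}
\item (Canino \cite{Ca1}) The closure of a bounded non-contractible domain has a closed geodesic. The same holds for an exterior domain: apply the result to $\Omega\cap B_R$ with $R$ large, and note that $\lambda$ vanishes on the convex boundary $\p B_R$.
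\item (Albrecht--Berg \cite{AB}) If $\p\Omega$ is real analytic, then $\T\backslash\Sigma$ has finitely many components.
\end{itemize}

\begin{prop}\label{p2.1}
The domains whose primitive closed geodesics are all simple and nondegenerate form a dense set.
\end{prop}

\noindent{\bf Proof.} Let $X$ be the separable Banach space of real power series $\sum a_\alpha x^\alpha$ with $\sum|a_\alpha|R^{|\alpha|}<\infty$, where $R$ is large. Let $\varphi$ range over a small ball of $X$, centered at a polynomial which approximates $d$ near $\p\Omega$. The zero set of $\varphi$ near $\p\Omega$ bounds a domain $\Omega_\varphi$. We prove the assertion for all $\varphi$ outside a meagre set.

\smallskip
{\sl Step 1. A form of Sard's theorem.} Let $F$ be a smooth map from an open subset of $X\times\R^n$ to $\R^l$. We claim that, for $\varphi$ outside a meagre set,
\begin{equation}\label{2.2}
{\rm Im}\,D_\varphi F\subset{\rm Im}\,D_zF\quad\mbox{at every zero $(\varphi,z)$ of $F$}.
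\end{equation}
Indeed, the zeros where $DF$ has rank $r$ are covered by countably many submanifolds, each defined by $r$ components of $F$ with independent differentials. At these zeros the tangent space is $\ker DF$. The projection of such a submanifold to $X$ is a smooth Fredholm map, and the zeros where \eqref{2.2} fails are critical points of it. The claim follows from the Sard--Smale theorem \cite{Sm}.

\smallskip
{\sl Step 2. The linearized system.} Let $c$ be a primitive closed geodesic of $\overline{\Omega_\varphi}$, parametrized by arclength. By \cite{AB}, it consists of finitely many maximal straight {\sl segments}, separated by geodesic arcs of the boundary. On each arc $\lambda$ is analytic and not identically zero, since a compact analytic hypersurface contains no segment.

Mark every $s$ for which the line element $(c(s),\pm c'(s))$ coincides with the line element at an end of some segment. The marks cut $c$ into straight and curved {\sl pieces}. By uniqueness for the geodesic flow of the boundary, two curved pieces with a common interior line element coincide, and we count them once. Consequently every curved piece has subarcs which meet no other piece. A {\sl bar} is a maximal connected union of collinear segments.

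The points, velocities and times at the marks solve a finite system $F(\varphi,z)=0$. It states that the speed is one, that consecutive data are related by straight motion or by the geodesic flow of the level sets of $\varphi$, and that curved pieces start on the boundary and tangentially to it. It also states that marked line elements which coincide for $c$ coincide. Below we shall add one or two more marks, with one more incidence condition. Only countably many systems arise in this way, so we may assume \eqref{2.2} for all of them. As polynomials are dense in $C^\infty$, the linearized system is then solvable for every smooth variation $\dot\varphi$ of $\varphi$.

Take $\dot\varphi$ vanishing on $c$ and near the marks. Let $Y$ be the component perpendicular to $c'$ of a corresponding variation of $c$. On each bar, $Y$ is a single affine field, tangent to the boundary at the two extreme points. Such fields form a space of dimension $2m$. On a curved piece, $Y$ takes values in the $m$-dimensional {\sl lateral} space $\{c',\nabla\varphi\}^\perp$. There it solves the Jacobi equation of the boundary, with right-hand side the lateral part of $-\lambda|\nabla\varphi|^{-1}\nabla\dot\varphi$. Its Cauchy data at each end are the lateral parts of $(Y,Y')$ on the adjacent bar.

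\smallskip
{\sl Step 3. Counting dimensions.} Suppose there are $n_1$ bars and $n_2$ curved pieces. Define a linear map $\mathcal M:\R^{2mn_1}\to\R^{2mn_2}$ as follows. Given the fields on the bars, transport the Cauchy data along each curved piece by the homogeneous Jacobi equation, and record the mismatch at the other end. The right-hand side is arbitrary on a subarc meeting no other piece, so $\dot\varphi$ can create any mismatch. Hence $\mathcal M$ is onto, and $n_1\geq n_2$.

On the other hand, each end of a curved piece belongs to exactly one bar, and each bar carries at least two such ends. Therefore $n_1=n_2$, each bar carries exactly two ends, and $\mathcal M$ is bijective. The bars and curved pieces then form a cycle, which $c$ runs through once. If $c$ has no segment, we mark one line element and use the lateral Cauchy data there in place of a bar; again $\mathcal M$ is bijective. In particular, $Y$ is uniquely determined by $\dot\varphi$.

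\smallskip
{\sl Step 4. Conclusion.} Suppose that $c(s_1)=c(s_2)$ with $s_1\neq s_2$, and add this incidence to the system. The two parameters do not belong to the same closed segment. So we can choose $Y$ as in Step 2, with right-hand side supported in subarcs that contain no mark or multiple point, such that $Y(s_2)=0$ and $Y(s_1)$ is any vector of an $m$-dimensional space. This $Y$ is the variation produced by some $\dot\varphi$. The linearized incidence forces $Y(s_1)\in{\rm span}\{c'(s_1),c'(s_2)\}$, which is impossible for $m\geq3$. Thus $c$ is simple.

Suppose next that a segment touches the boundary at an interior point $x$ of the segment, and add the condition $\varphi(x)=0$. For $\dot\varphi$ supported near $x$ we have $Y=0$, so the linearized condition reads $\dot\varphi(x)=0$. This is absurd. Hence $\Sigma$ is the union of the curved pieces.

Finally let $Y\in\ker\cQ$. By \eqref{2.1}, $Y\cdot c'$ is constant, and we may subtract a multiple of $c'$ to make it zero. Then $Y$ is affine on the segments, is a lateral Jacobi field on the arcs, and has matching lateral Cauchy data. As $\mathcal M$ is injective, $Y=0$. \qed

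\medskip
The next lemma contains all that we shall use about a nondegenerate geodesic. By scaling we may assume that its length is one.

\begin{lem}\label{l2.2}
Let $c$ be a simple nondegenerate closed geodesic of length one, and let $\cS=\{c(\cdot+\theta):\theta\in\T\}$. There are $n\geq0$, $M_0>0$ and a continuous map $\fb:C(\T;\R^N)\to\R^n$ such that:
\begin{itemize}
\item[(G1)] Every closed geodesic of length one uniformly close to $\cS$ belongs to $\cS$.
\item[(G2)] Every $1$-Lipschitz loop $\gamma$ uniformly close to $\cS$ with $\fb(\gamma)=0$ satisfies $\int|\gamma'|^2+M_0\int d_-(\gamma)\geq1$.
\item[(G3)] There is a $C^1$-continuous family of constant speed loops $c_z$ in $\overline\Omega$, $z\in\R^n$, $|z|\leq z_0$, with $c_0\in\cS$, $|\fb(c_z)-z|\leq|z|/2$, and length $L_z<1$ for $z\neq0$.
\end{itemize}
\end{lem}

\noindent{\bf Proof.} Let $\cX_0$ be the set of $C^1$ fields orthogonal to $\nabla d(c)$ in a neighborhood of $\Sigma$. It is dense in $\cX$.

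(G1) Suppose that closed geodesics $c_j\notin\cS$ of length one tend to $c$. Their multipliers $\lambda_j$ are bounded and tend weakly to $\lambda$. After a shift of the parameter, $\Delta_j:=c_j-c$ is $L^2$-orthogonal to $c'$. Test the difference of the two equations with $\Delta_j$. Since $d\geq0$ on both curves, Taylor's formula gives
$$\int|\Delta_j'|^2+\int\lambda\,d(c_j)\leq C\int|\Delta_j|^2 .$$
So a subsequence of $\Delta_j/\|\Delta_j\|_2$ tends weakly in $H^1$ to some $Y\neq0$ with $\int Y\cdot c'=0$ and $\int\lambda|Y\cdot\nabla d|=0$. Thus $Y\in\cX$. For $Z\in\cX_0$ and large $j$,
$$\int\Delta_j'\cdot Z'=\int\lambda_j\big(\nabla d(c_j)-\nabla d(c)\big)\cdot Z .$$
In the limit $\cQ(Y,Z)=0$, which contradicts nondegeneracy.

(G2) Let $Y_1,\dots,Y_n$ be an $L^2$-orthonormal basis of eigenfields for the negative eigenvalues of $\cQ$ on $\cX$. By \eqref{2.1}, $Y_a\cdot c'=Y_a'\cdot c'=0$. For $\gamma$ near $\cS$ there is a unique shift $\theta$ such that $Y=\gamma(\cdot-\theta)-c$ is small and $L^2$-orthogonal to $c'$. Put $\fb(\gamma)=(\int Y\cdot Y_a)_a$, and extend $\fb$ by a cutoff. The functional
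$$\int|\gamma'|^2+\lambda\big(\Lambda d(\gamma)^2-2d(\gamma)\big)$$
is critical at $c$, with value $1$ and quadratic part $\cQ(Y)+\Lambda\int\lambda(Y\cdot\nabla d)^2$. For large $\Lambda$, compactness shows that this form is coercive in $H^1$ on the fields $L^2$-orthogonal to $c'$ and the $Y_a$. The remainder is $O(\|Y\|_\infty\|Y\|_2^2)$. Since $\Lambda d^2-2d\leq3d_-$ for small $|d|$, we get (G2) with $M_0=3\|\lambda\|_\infty$.

(G3) Approximate $Y_a$ in $H^1$ by $\tilde Y_a\in\cX_0$. Correct $c+\sum z_a\tilde Y_a$ by $O(|z|^2)$ in the direction $\nabla d$, to obtain a loop $\tilde c_z$ in $\overline\Omega$ with $d(\tilde c_z)=d(c)$ near $\Sigma$. Then
$$\int|\tilde c_z'|^2=\int|\tilde c_z'|^2-2\lambda d(\tilde c_z)=1+\cQ\Big(\sum z_a\tilde Y_a\Big)+o(|z|^2)<1$$
for small $z\neq0$. Let $c_z$ be $\tilde c_z$ with constant speed. As $Y_a'\cdot c'=0$, this reparametrization moves points by a small multiple of $|z|$. The bound for $\fb(c_z)$ follows. \qed

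\section{Chains of bubbles}

In the rest of the paper, $C$ and the constants in $O(\cdot)$ depend only on $N$, unless a subscript says otherwise. The number $\delta>0$ is small and depends only on $N$. Put $\Gamma(x)=|x|^{-m}$, $\la x\ra=1+|x|$, and
$$\kappa_0=m|\mathbb S^{N-1}|,\quad\kappa=2\sum_{j\geq1}j^{-m},\quad T=\frac{m\kappa}2,\quad\beta=\frac{m-1}{2^mT}\int_\R(1+s^2)^{-\frac m2}ds .$$
The bubbles $U_q(y)=q\,(q^{4/m}+|y|^2)^{-m/2}$ satisfy $-\Delta U_q=NmU_q^{p_s}$ and $Nm\int U_q^{p_s}=\kappa_0q$. We write
$$p=p_s+c_N\mu^m,\quad0<\mu\leq\delta^2,\quad c_N=\frac{(p_s+1)\kappa\kappa_0}{Nm\int U_1^{p_s+1}},$$
so that $\e_N=c_N\delta^{2m}$ and $0<\sigma\leq\delta$. Let
$$f(t)=Nm\,\mu^{-N}(\mu^mt_+)^p,\qquad F(t)=\int_0^tf .$$
Note that $|f'(t)|\leq C\mu^2|t|^{p-1}$. If $v\not\equiv0$ solves $-\Delta v=f(v)$ in $k\Omega$, vanishes on the boundary and satisfies \eqref{1.2}, then $v>0$, and a multiple of $v(kx)$ solves \eqref{1.1}.

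The symbol $o(1)$ refers to $k\to\infty$ with $\mu$ and all other parameters fixed. In this limit $\Omega$ may be replaced by any sequence $\Omega_k\to\Omega$, with $d_k\to d$ in $C^\infty$. All estimates are uniform under this replacement, and we omit the index.

\medskip
We begin with one bubble in a given background $\psi$. Let $B=B_{1/4}$. Fix radial cutoff functions $\chi\geq0$ and $\zeta$, with $0\not\equiv\chi\in C_c^\infty(B_{1/2})$, $\zeta\in C_c^\infty(B_{1/5})$ and $\zeta=1$ on $B_{1/8}$. Put $Z_0=\chi$, $Z_a=\p_a\chi$ for $1\leq a\leq N$, and $\rho=-\Delta((1-\zeta)\Gamma)$. For a large $C_0=C_0(N)$, let
$$\mathcal O=\big\{(q,\psi)\in(\tfrac12,2)\times C^{1,1/2}(\overline B):\;\|\psi\|_{C^{1,1/2}}<C_0,\;\psi>-1\big\}.$$

\begin{lem}\label{l3.1}
For $(q,\psi)\in\mathcal O$ there are a function $W$ and numbers $t_0,\dots,t_N$, which are $C^1$ in $(q,\psi)$ and equivariant under $O(N)$, such that
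$$-\Delta W=f(W+\psi)+\mu^{-2}\sum_{a=0}^Nt_aZ_a(x/\mu)\;\mbox{ in }B,\quad\int Z_a(x/\mu)(W+\psi)=0\;\mbox{ for }a\geq1 .$$
They have the following properties, where $R$ and $\tilde R$ are $O(\delta)$ in $C^1(\mathcal O)$.
\begin{itemize}
\item[(i)] $t_0=0$ if and only if $q\psi(0)=\kappa+R(q,\psi)$.
\item[(ii)] The vector $\Phi:=\kappa_0^{-1}\mu^{-2}\sum_{a\geq1}t_a\int Z_a(x/\mu)\nabla(W+\psi)$ equals $q\nabla\psi(0)+\tilde R(q,\psi)$, and $|t_a|\leq C\mu|\Phi|$ for $a\geq1$.
\item[(iii)] The function
$$E(q,\psi):=f(\psi+\zeta W)-\zeta f(\psi+W)-f(\psi)+(2\nabla\zeta\cdot\nabla+\Delta\zeta)(W-q\Gamma)$$
is supported in $B_{1/5}$ and is $O(\delta)$ in $C^1(B)$. The map $E:\mathcal O\to C(\overline B)$ is $C^1$, and its derivative is $O(\delta)$ even when $\psi$ is measured in the sup norm.
\end{itemize}
\end{lem}

\noindent{\bf Proof.} Put $y=x/\mu$, $U=U_q$, $W=\mu^{-m}U(y)+\phi(y)$ and $s=\phi+\psi(\mu y)$. With $L=-\Delta-Nmp_sU^{p_s-1}$, we solve on $\R^N$
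\begin{equation}\label{3.1}
L\phi=\sum_at_aZ_a+Nm\,{\bf1}_{B/\mu}\big[c_NU^{p_s}\log U+p_sU^{p_s-1}\psi(\mu y)+\mathcal R\big],
\end{equation}
together with $\int Z_as=0$ for $0\leq a\leq N$. Here
$$\mathcal R=\mu^{-m}\big[(U+\mu^ms)^p-U^{p_s}\big]-p_sU^{p_s-1}s-c_NU^{p_s}\log U .$$
We measure $\phi$ by $\sup\la y\ra^{1/2}|\phi|$, and right-hand sides by $\sup\la y\ra^{5/2}|\cdot|$.

In these spaces $L$ is a compact perturbation of the isomorphism $-\Delta$. Its kernel is spanned by $\p_qU$ and the $\p_aU$, see \cite{BE}. The pairings of these functions with the $Z_a$ form a diagonal matrix with nonzero diagonal entries. Hence $(\phi,t)\mapsto(L\phi-\sum t_aZ_a,(\int Z_a\phi)_a)$ is injective and of index zero, so it is invertible, uniformly in $q$.

For $\phi$ in a bounded set we have $-U/2\leq\mu^ms\leq CU$ on $B/\mu$. By Taylor's formula, $\mathcal R$ and its derivatives in $q$ and $s$ are bounded there by
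$$C\la y\ra^{-4}\big((\mu\la y\ra)^m+\mu^m|\log\mu|^2\big)\leq C\mu^{3/2}\la y\ra^{-5/2}.$$
The contraction principle gives a solution $(\phi,t)$. It is bounded together with its first derivatives in $(q,\psi)$, with $\psi$ measured in the sup norm. Uniqueness gives the equivariance.

Multiply \eqref{3.1} by $\p_qU$ and by $\p_aU$. By scaling,
$$\int U^{p_s}\log U\,\p_qU=-\frac1{(p_s+1)q}\int U_1^{p_s+1}.$$
Using $\psi(\mu y)=\psi(0)+\mu y\cdot\nabla\psi(0)+O(|\mu y|^{3/2})$, we obtain in $C^1(\mathcal O)$
$$-qt_0\int Z_0\p_qU=\kappa_0(q\psi(0)-\kappa)+O(\mu),\quad t_a\int Z_a\p_aU=\kappa_0\mu q\,\p_a\psi(0)+O(\mu^{3/2}).$$
Moreover $\int Z_a(x/\mu)\p_b(W+\psi)dx=\mu(\int Z_a\p_bU+O(\mu^m))$. As $\mu^{1/2}\leq\delta$, this proves (i) and (ii). On $\{\frac1{10}<|x|<\frac14\}$ we have $W-q\Gamma=O(\mu^{1/2})$ and $-\Delta(W-q\Gamma)=f(W+\psi)=O(\mu^2)$, with the same bounds for the derivatives in $(q,\psi)$. On $B_{1/8}$ we have $E=-f(\psi)$. Interior estimates give (iii). \qed

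\medskip
A {\sl chain} is a family of points $\xi=(\xi_i)_{i\in\Z/k\Z}$. We write $|i-j|$ for the cyclic distance, and
$$b_i=\xi_{i+1}-\xi_i,\quad e_i=b_i/|b_i|,\quad a_i=b_i-b_{i-1},\quad h_i=k\,d(\xi_i/k).$$
Fix $M\geq1$ and $r_0>0$, and put $A=M/k$, $h=(\beta/A)^{1/m}$. The chain is {\sl admissible} if, for all $i$ and $j$,
\begin{equation}\label{3.2}
\big||b_i|-1\big|\leq3\delta,\quad|a_i|\leq A,\quad h_i\geq h,\quad|\xi_i-\xi_j|\geq\tfrac34\min(|i-j|,r_0k).
\end{equation}
The constants $C$ do not depend on $M$ or $r_0$; these affect only how large $k$ must be. For instance, a ball of radius $R\geq1$ contains at most $CR$ points of the chain if $R\leq r_0k/4$, and never more than $k$. So for large $k$,
\begin{equation}\label{3.3}
\#\{j:\;\xi_j\in B_R(x)\}\leq CR^{5/4}\quad\mbox{for all }x\in\R^N,\;R\geq1 .
\end{equation}

\begin{lem}\label{l3.2}
For a family of points satisfying \eqref{3.3}, let $\omega=\sum_j\la x-\xi_j\ra^{-m}$ and $V=\omega^{4/m}$. Then, for $R\geq1$,
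$$\omega\leq C,\quad\Gamma*V\leq C,\quad\Gamma*(V\omega)\leq C\omega,\quad\int_{B_R(x)}V\omega\leq CR^{5/4}.$$
\end{lem}

\noindent{\bf Proof.} The first bound is clear. Let $s=\max(1,4/m)$, so that $ms<N$. The $L^s$ average of $\la\cdot-\xi_j\ra^{-m}$ over $B_R(x)$ is at most $C(R+|x-\xi_j|)^{-m}$. Hence that of $\omega$ is at most $CR^{5/4-m}$. The average of $V$ is then at most $CR^{5/m-4}\leq CR^{-7/3}$, and a dyadic sum gives $\Gamma*V\leq C$. The third bound follows from this and
$$\Gamma(x-y)\la y-\xi_j\ra^{-m}\leq C\la x-\xi_j\ra^{-m}\big(\Gamma(x-y)+\Gamma(y-\xi_j)\big).$$
Finally, $R^{-m}\int_{B_R(x)}V\omega\leq C\inf_{B_R(x)}\Gamma*(V\omega)\leq CR^{5/4-m}$. \qed

\medskip
Let $\cG$ be the Dirichlet Green operator of $k\Omega$. All functions are extended by zero outside $k\Omega$. For numbers $q_i$ and a continuous function $g$ on $k\overline\Omega$, put
$$\psi=\cG\Big(\sum_jq_j\rho(\cdot-\xi_j)+g\Big),\qquad\psi_i=\psi(\xi_i+\cdot)|_B .$$
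The outer problem is
\begin{equation}\label{3.4}
g=f(\psi)+\sum_jE(q_j,\psi_j)(\cdot-\xi_j),\qquad q_i\psi(\xi_i)=\kappa+R(q_i,\psi_i).
\end{equation}

\begin{prop}\label{p3.3}
For large $k$ and admissible $\xi$, problem \eqref{3.4} has a solution with $|q_i-1|\leq C\delta$ and $|g|\leq C\delta V\omega$. Let $W_i$, $\Phi_i$ be given by Lemma \ref{l3.1} for $(q_i,\psi_i)$, and put
$$v=\psi+\sum_i(\zeta W_i)(\cdot-\xi_i),\qquad J(\xi)=\frac1{\kappa_0}\int\frac12|\nabla v|^2-F(v).$$
Then $J$ is $C^1$ and $\p_{\xi_i}J=-\Phi_i$. If $\xi$ is a critical point of $J$, then $-\Delta v=f(v)$.
\end{prop}

\noindent{\bf Proof.} By \eqref{3.2}, $\omega\leq Ch^{1-m}$ outside $k\Omega$. So Lemma \ref{l3.2} and the maximum principle give
\begin{equation}\label{3.5}
|\kappa_0^{-1}\Gamma*s-\cG s|\leq Ch^{1-m}\;\mbox{ on }\R^N,\quad\mbox{if }|s|\leq V\omega .
\end{equation}
Denote this difference by $H$ when $s=\sum q_j\rho(\cdot-\xi_j)$. Then
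\begin{equation}\label{3.6}
\psi=\sum_jq_j((1-\zeta)\Gamma)(\cdot-\xi_j)-H+\cG g .
\end{equation}

Use the norm $\max|q_i|+\sup|g|/(V\omega)$, and work in the ball of small radius $\delta_1$ about $(q,g)=(1,0)$. Interior estimates show that $(q_i,\psi_i)\in\mathcal O$ there. At the center, \eqref{3.4} holds up to an error $O(\delta)$. Throughout the ball, the linearization of \eqref{3.4} is within $O(\delta_1+\delta)$ of
$$(\dot q,\dot g)\mapsto\Big(\dot g,\;\kappa\dot q_i+\sum_{j\neq0}|j|^{-m}\dot q_{i+j}+\cG\dot g(\xi_i)\Big).$$
The convolution acting on $\dot q$ has symbol $2S_0$, where
\begin{equation}\label{3.7}
S_0(\theta)=\sum_{j\geq1}j^{-m}(1+\cos j\theta)>0 .
\end{equation}
By Wiener's lemma, its inverse is a convolution with an $\ell^1$ kernel. Fix $\delta_1=\delta_1(N)$ small, and then $\delta\ll\delta_1$. The contraction principle gives a unique solution in the ball, and it lies at distance $O(\delta)$ from the center. By Lemma \ref{l3.1}(iii) and interior estimates, $g$ is bounded in $C^1$ and $\psi$ in $C^{2,1/2}$ near the chain.

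The definitions of $E$ and $\rho$ now give
\begin{equation}\label{3.8}
-\Delta v=f(v)+\mu^{-2}\sum_i\sum_{a\geq1}t_{ia}Z_a\Big(\frac{x-\xi_i}\mu\Big),\qquad\int Z_a\Big(\frac{x-\xi_i}\mu\Big)v=0\;\;(a\geq1),
\end{equation}
and $|v|\leq C_\mu\omega$. To vary $\xi$, pull \eqref{3.4} back by a diffeomorphism which depends smoothly on $\xi$, is a translation on each $B_{1/4}(\xi_i)$, and is the identity outside the balls $B_{1/3}(\xi_i)$. The nonlinear terms become independent of $\xi$, so the implicit function theorem shows that $v$ is $C^1$ in $\xi$. Differentiating the constraints in \eqref{3.8}, we find $\p_{\xi_i}J=-\Phi_i$. The last assertion follows from Lemma \ref{l3.1}(ii). \qed

\medskip
The same construction applies with $\R^N$ in place of $k\Omega$. It also gives existence and uniqueness for \eqref{3.4} when the chain is straight and infinite, $\xi_j=jb$ for $j\in\Z$, with $||b|-1|\leq3\delta$.

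\section{Force and energy of a chain}

For a pair ${\bf s}=(s^\perp,s^\parallel)$ of sequences in $\ell^1(\Z)$ and vectors $Y_i\in\R^N$, define
$$({\bf s}\star Y)_i=\sum_j\big[s_j^\perp(I-e_i\otimes e_i)+s_j^\parallel\,e_i\otimes e_i\big]Y_{i+j}.$$
Since $|e_{i+1}-e_i|\leq CA$, these operators compose like ordinary convolutions, up to an error $o(1)$ in the operator norm of $\ell^\infty$. The following is the key estimate.

\begin{prop}\label{p4.1}
There are even sequences $K^\perp,K^\parallel\in\ell^1(\Z)$, depending only on $N$, with sum one and strictly positive Fourier transforms, such that for ${\bf K}=(K^\perp,-K^\parallel)$ and large $k$,
\begin{equation}\label{4.1}
\Phi_i=T({\bf K}\star a)_i+T\beta h_i^{-m}\nabla d(\xi_i/k)+O(\delta A).
\end{equation}
\end{prop}

\noindent{\bf Proof.} {\sl Step 1. The boundary.} We claim that
\begin{equation}\label{4.2}
-\nabla H(\xi_i)=T\beta h_i^{-m}\nabla d(\xi_i/k)+O(\delta A),\qquad H(\xi_{i+1})-H(\xi_{i-1})=O(\delta A).
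\end{equation}
By \eqref{3.5} and the gradient estimate for harmonic functions, we may take all $q_j=1$. We argue along an arbitrary sequence of chains and indices. If $h_i/h\to\infty$, all terms are $o(A)$.

If $h_i/h$ is bounded, rescale by $h_i$ around $\xi_i$. The domain tends to a half-space. As $Ah_i\to0$, the chain tends to a line in this half-space. The line is therefore parallel to the boundary, at distance one from it. The rescaled functions $|b_i|h_i^{m-1}H$ are bounded and harmonic. Their boundary values tend to
$$\int_\R(1+s^2)^{-\frac m2}ds\;{\rm dist}(x,\mbox{line})^{1-m}.$$
So the limit is given by the same formula with the reflected line, and \eqref{4.2} follows.

\smallskip
{\sl Step 2. Reflection through a bubble.} Put $\vartheta_i=q_{i+1}-q_{i-1}$ and $\Lambda=A+\max|\vartheta_i|$. Choose any point of the chain, call it $\xi_0$, and translate it to the origin. Let $\check\psi(x)=\psi(-x)$, and likewise for other functions. Let $\check\xi_j=-\xi_{-j}$. For $|j|\leq k/2$,
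\begin{equation}\label{4.3}
\xi_j-\check\xi_j=\sum_{|l|<|j|}(|j|-|l|)a_l=O(Aj^2),\qquad|q_j-q_{-j}|\leq\Lambda|j| .
\end{equation}
Since $A(r_0k)^2\geq1$ for large $k$, \eqref{3.2} gives
\begin{equation}\label{4.4}
\min(1,\Lambda j^2)\leq C\Lambda\la x\ra^2\quad\mbox{on }B_2(\xi_j)\cup B_2(\check\xi_j).
\end{equation}

In this step, $\omega$ and $V$ are the weights of the doubled family $\{\pm\xi_j\}$, and $\Theta=\la x\ra^2\omega+\la x\ra$. We first show that
\begin{equation}\label{4.5}
|\Gamma*s|\leq C\Theta\quad\mbox{if $s$ is odd, integrable and }|s|\leq V\Theta .
\end{equation}
For $|y|\leq2\la x\ra$ we have $\Theta(y)\leq C(\la x\ra^2\omega(y)+\la x\ra)$, and Lemma \ref{l3.2} applies. For $|y|\geq2\la x\ra$, oddness allows us to replace the kernel by $\frac12(\Gamma(x-y)-\Gamma(x+y))=O(|x||y|^{-m-1})$. This part is at most
$$C|x|\int_{|y|\geq2}V\big(\omega|y|^{1-m}+|y|^{-m}\big)dy\leq C|x|,$$
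again by Lemma \ref{l3.2}, because $m-1>\frac54$.

Let $\Lambda'=\sup|g-\check g|/(V\Theta)$, which is finite. By \eqref{4.3} and \eqref{4.4}, the odd part of $\sum q_j\rho(\cdot-\xi_j)$ is at most $C\Lambda V\Theta$. The difference in \eqref{3.5} is harmonic in $B_h$, so its odd part is at most $Ch^{-m}|x|\leq CA|x|$ everywhere. Hence \eqref{4.5} gives
$$|\psi-\check\psi|\leq C(\Lambda+\Lambda')\Theta .$$
By equivariance, the first equation of \eqref{3.4} yields
$$g-\check g=f(\psi)-f(\check\psi)+\sum_j\Big[E\big(q_j,\psi(\xi_j+\cdot)\big)(x-\xi_j)-E\big(q_{-j},\check\psi(\check\xi_j+\cdot)\big)(x-\check\xi_j)\Big].$$
Here $|f(\psi)-f(\check\psi)|\leq C\mu^2V|\psi-\check\psi|$. The $j$-th bracket is supported in $B_1(\xi_j)\cup B_1(\check\xi_j)$, and it is at most $C\delta(\Lambda+\Lambda')\la x\ra^2$. If $|\xi_j-\check\xi_j|\leq1$, this follows from the Lipschitz bounds in Lemma \ref{l3.1}(iii) and from \eqref{4.3}--\eqref{4.4}. Otherwise it follows from $|E|\leq C\delta$ and \eqref{4.4}. Therefore $\Lambda'\leq C\delta(\Lambda+\Lambda')$, that is $\Lambda'\leq C\delta\Lambda$. By interior estimates,
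\begin{equation}\label{4.6}
\|\psi-\check\psi\|_{C^{1,1/2}(B_3)}\leq C\Lambda,\qquad\|\cG g-\cG g(-\,\cdot)\|_{C^1(B_3)}\leq C\delta\Lambda .
\end{equation}

\smallskip
{\sl Step 3. Linearization.} Under reflection, $R$ is invariant and $\tilde R$ changes sign. So \eqref{4.6} and $|\xi_1-\check\xi_1|\leq A$ show that the four quantities
$$\tilde R(q_0,\psi_0),\quad R(q_1,\psi_1)-R(q_{-1},\psi_{-1}),\quad\nabla\cG g(0),\quad\cG g(\xi_1)-\cG g(\xi_{-1})$$
are $O(\delta\Lambda)$. Subtract the second equations of \eqref{3.4} for $i=1$ and $i=-1$. Using \eqref{3.6} and \eqref{4.2}, we get
$$\kappa\vartheta_0+\sum_{j\neq0}\big[q_{j+1}\Gamma(\xi_{j+1}-\xi_1)-q_{j-1}\Gamma(\xi_{j-1}-\xi_{-1})\big]=O(\delta\Lambda).$$
Similarly, Lemma \ref{l3.1}(ii) gives
$$\Phi_0=m\sum_{1\leq j<k/2}\Big[q_j\frac{\xi_j}{|\xi_j|^{m+2}}-q_{-j}\frac{\check\xi_j}{|\check\xi_j|^{m+2}}\Big]-\nabla H(0)+O(\delta\Lambda).$$
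In both sums the $j$-th term is $O(\Lambda|j|^{-m})$ for $|j|\leq r_0k$. The other terms add up to $O_{r_0}(k^{1-m})=o(A)$. We may thus linearize term by term, and we obtain
\begin{equation}\label{4.7}
\kappa\vartheta_0+\sum_{j\neq0}|j|^{-m}\vartheta_j=m\sum_{j\geq1}\frac{e_0\cdot(b_j+b_{j-1}-b_{-j}-b_{-j-1})}{j^{m+1}}+O(\delta\Lambda),
\end{equation}
\begin{equation}\label{4.8}
\Phi_0=m\sum_{j\geq1}\Big[\frac{q_j-q_{-j}}{j^{m+1}}e_0+\frac{(I-Ne_0\otimes e_0)(\xi_j-\check\xi_j)}{j^{m+2}}\Big]-\nabla H(0)+O(\delta\Lambda).
\end{equation}

These identities hold at every point of the chain. Up to $o(A)$, the sum on the right of \eqref{4.7} is the convolution of $(a_l\cdot e_l)_l$ with an $\ell^1$ kernel. By \eqref{3.7} and Wiener's lemma, we get $\Lambda\leq CA$, and $\vartheta$ is such a convolution up to $O(\delta A)$. Insert this in \eqref{4.8}, using $q_j-q_{-j}=\vartheta_{1-j}+\vartheta_{3-j}+\dots+\vartheta_{j-1}$ and \eqref{4.3}. This gives \eqref{4.1} with some even $\ell^1$ kernels $K^\perp$, $K^\parallel$.

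\smallskip
{\sl Step 4. The symbols.} Let $S_1=\sum_{j\geq1}j^{-m-1}\sin j\theta$ and $S_2=\sum_{j\geq1}j^{-m-2}(1-\cos j\theta)$. Taking Fourier transforms in \eqref{4.7} and \eqref{4.8}, we find
$$T\hat K^\perp=\frac{mS_2}{1-\cos\theta},\qquad T\hat K^\parallel=m\,\frac{(m+1)S_2-mS_1^2/S_0}{1-\cos\theta}.$$
The Cauchy--Schwarz inequality gives $S_1^2\leq S_0S_2$. Hence $\hat K^\parallel\geq\hat K^\perp\geq m/T$. Both symbols tend to $1$ as $\theta\to0$. \qed

\medskip
The error in \eqref{4.1} is small compared with $A$, but it is not $o(A)$. The next two results are exact in the limit $k\to\infty$.

\begin{prop}\label{p4.2}
There is $\fe=\fe(N,p)$ with $\sigma\fe=T+O(\delta)$ such that, uniformly for admissible chains,
$$J(\xi)=\fe\sum_i|b_i|^\sigma+o(k).$$
\end{prop}

\noindent{\bf Proof.} Testing \eqref{3.8} with $v$ gives $J=\sum J_i$, where
$$J_i=\frac1{\kappa_0}\Big(\frac12-\frac1{p+1}\Big)\int vf(v)\frac{\la x-\xi_i\ra^{-m}}\omega .$$
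Since $vf(v)/\omega\leq C_\mu V\omega$, Lemma \ref{l3.2} shows that the region $|x-\xi_i|>R$ contributes $O_\mu(R^{5/4-m})$. Take any sequence of chains and indices with $k\to\infty$, and translate $\xi_i$ to the origin. A subsequence tends to a straight chain in $\R^N$, and $(q,g)$ tends locally uniformly to the unique solution of \eqref{3.4} for that chain. Thus $J_i=\fe(|b_i|)+o(1)$ for a continuous function $\fe(\ell)$.

To identify this function, take for $\xi$ the regular $k$-gon of side $\ell$ centered at the origin of $\R^N$, and write $J=J_k(\ell)$. The map $v\mapsto t^{-2/(p-1)}v(\cdot/t)$ multiplies the energy by $t^\sigma$. Differentiate at $t=1$ and use \eqref{3.8}. As $|t_{ia}|\leq C\mu|\Phi_i|=O(1/k)$, we get
$$\sigma J_k=-\sum_i\xi_i\cdot\Phi_i+O_\mu(1)=\ell J_k'(\ell)+O_\mu(1).$$
Dividing by $k$ and integrating in $\ell$, we see that $\fe(\ell)=\fe\,\ell^\sigma$. Finally $-\xi_i\cdot a_i=\ell^2$, so \eqref{4.1} gives $-\xi_i\cdot\Phi_i=T+O(\delta)$. Hence $\sigma\fe=T+O(\delta)$. \qed

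\begin{prop}\label{p4.3}
Take admissible chains with $k\to\infty$ and $k\max|\Phi_i|\to0$. Suppose that the polygons $i/k\mapsto\xi_i/k$ converge uniformly to a loop $\gamma$. Then $\gamma$ is a closed geodesic. The image of $k^{-1}vf(v)dx$ under $x\mapsto x/k$ tends weakly to a positive multiple of arclength on $\gamma$.
\end{prop}

\noindent{\bf Proof.} By \eqref{3.2}, $\gamma$ is a simple $C^{1,1}$ loop in $\overline\Omega$, and the derivatives converge uniformly. By the previous proof, the image of $k^{-1}vf(v)dx$ tends to a positive multiple of the measure $|\gamma'|^\sigma ds$ on $\gamma$. Since $2m>N$, we have $\int v^2\leq C_\mu k^2$. Testing \eqref{3.8} with $\phi(x/k)v$, $\phi\in C_c^\infty$, then shows that $k^{-1}|\nabla v|^2dx$ has the same limit.

For $X\in C_c^1(\R^N;\R^N)$, multiply \eqref{3.8} by $X(x/k)\cdot\nabla v$. We obtain the Pohozaev identity
$$\frac1k\int\Big[\Big(\frac{|\nabla v|^2}2-F(v)\Big)I-\nabla v\otimes\nabla v\Big]:DX\Big(\frac xk\Big)=\frac12\int_{k\p\Omega}|\nabla v|^2(X\cdot\nabla d)\Big(\frac xk\Big)+o(1).$$
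The choice $X=\nabla d$ shows that the boundary measures are bounded. Along a subsequence we get
$$\int_\T\mathbb A(s):DX(\gamma)\,|\gamma'|^\sigma ds=\int_{\p\Omega}X\cdot\nabla d\;d\nu .$$
Here $\nu\geq0$ is a measure and $\mathbb A$ is a bounded symmetric matrix field. Its trace is a positive constant, because $\frac{N-2}2>\frac N{p+1}$.

Testing with $X$ supported off $\gamma$ shows that $\nu$ is carried by $\gamma$. Now take $X$ vanishing on $\gamma$. By Whitney's extension theorem its normal derivatives are arbitrary continuous functions, so $\mathbb A$ annihilates the normal space. Hence $\mathbb A$ is a positive constant times $\gamma'\otimes\gamma'/|\gamma'|^2$. The identity then says that
$$(|\gamma'|^{\sigma-2}\gamma')'=-\lambda\nabla d(\gamma),$$
where $\lambda\geq0$ vanishes off the contact set. On the contact set $\gamma'\cdot\nabla d=0$. So $|\gamma'|$ is constant and $\gamma$ is a closed geodesic. \qed

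\section{Existence for $p_s<p<p_s+\e_N$}

Let $\cS$ be a $C^1$-compact set of simple closed geodesics of length one which satisfies (G1)--(G3). We identify a polygon $\gamma=(\gamma_i)_{i\in\Z/k\Z}$ with the piecewise linear loop $i/k\mapsto\gamma_i$, and put
$$\gamma_i'=k(\gamma_{i+1}-\gamma_i),\quad\gamma_i''=k(\gamma_i'-\gamma_{i-1}'),\quad\|\gamma\|_1=\frac1k\sum|\gamma_i| .$$
Let ${\rm dist}_1(\gamma)=\min_{c\in\cS}\frac1k\sum|\gamma_i-c(i/k)|$. Gradients refer to the scalar product $\frac1k\sum Y_i\cdot Z_i$. Put $w(t)=\beta k^{1-m}t^{-m}$ for $t>0$, and $w(t)=\infty$ for $t\leq0$. Define
$$\cN(M,r)=\big\{\gamma:\;{\rm dist}_{W^{1,\infty}}(\gamma,\cS)<r,\;\;|\gamma_i''|<M,\;\;w(d(\gamma_i))<M\;\mbox{ for all }i\big\}.$$
Fix $r\leq\delta$ so small that, for each $M$, the chains $k\gamma$ with $\gamma\in\cN(M,3r)$ are admissible for some $r_0$ and all large $k$. This is possible because the loops of $\cS$ are simple. Then fix $M$ large compared with $1$, $M_0$ and $\|D^2d\|_\infty$.

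\medskip
We first remove the kernel $\bf K$ by a change of variables. By the Wiener--L\'evy theorem, $(\hat K^\perp)^{-1/2}$ and $(\hat K^\parallel)^{-1/2}$ have absolutely convergent Fourier series. Truncating these, we get finitely supported even sequences $s^\perp$, $s^\parallel$ with sum one and $\ell^1$ norm at most $C$, such that $s^\perp*K^\perp*s^\perp$ and $s^\parallel*K^\parallel*s^\parallel$ are within $\delta$ of the unit of $\ell^1$. Put
$$\Psi(\gamma)={\bf s}\star\gamma,\qquad\cJ(\gamma)=\frac{J(k\Psi(\gamma))}{k\sigma\fe}-\frac1\sigma,$$
where $\star$ is formed with $e_i=\gamma_i'/|\gamma_i'|$. We compare $\cJ$ with the model
$$\cJ_0(\gamma)=\frac1k\sum_i\Big[\fl(|\gamma_i'|)+\mathcal W(d(\gamma_i))\Big],\qquad\mathcal W(t)=\int_t^\infty\min(w,2M).$$
Here $\fl$ is smooth and strictly concave on $(0,\infty)$, with $\fl(t)=(t^\sigma-1)/\sigma$ for $t\geq\frac12$ and $\fl(t)\to-\infty$ as $t\to0$. We set $\fl(0)=-\infty$. Note that $\mathcal W\geq0$ and $\mathcal W(t)=2Mt_-+o(1)$ uniformly. With $\pi_i=\fl'(|\gamma_i'|)e_i$, we have
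\begin{equation}\label{5.1}
(\nabla\cJ_0)_i=-k(\pi_i-\pi_{i-1})-\min\big(w(d(\gamma_i)),2M\big)\nabla d(\gamma_i).
\end{equation}

\begin{lem}\label{l5.1}
For large $k$, $\cJ$ is defined on $\cN(2M,2r)$, and there $k\max|\Phi_i|\leq C\|\nabla\cJ\|_\infty$ for the chain $k\Psi(\gamma)$. Moreover, there is a function $P$ on the space of all polygons such that
$$\cJ=\cJ_0+P\;\mbox{ on }\cN(M,r),\quad\sup|P|=o(1),\quad|P(\gamma)-P(\tilde\gamma)|\leq\frac M8\|\gamma-\tilde\gamma\|_1 .$$
\end{lem}

\noindent{\bf Proof.} As $\bf s$ is even with sum one, $\Psi(\gamma)=\gamma+k^{-2}{\bf t}\star\gamma''$ for a finitely supported pair $\bf t$. Hence, on $\cN(2M,2r)$,
$$\Psi(\gamma)-\gamma=o(1/k),\quad\Psi(\gamma)'-\gamma'=o(1),\quad\Psi(\gamma)''={\bf s}\star\gamma''+o(1).$$
Also, the transpose of $D\Psi$ is ${\bf s}\star$ up to $o(1)$ in the operator norm of $\ell^\infty$. In particular $\Psi(\gamma)\in\cN(CM,3r)$. Since $k\,d(\gamma_i)\to\infty$, the vector $w(d)\nabla d$ changes by $o(1)$ over distances $O(1/k)$.

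Now ${\bf s}\star{\bf K}\star{\bf s}\star$ is within $C\delta$ of the isometry $I-2e_i\otimes e_i$. So the transpose of $D\Psi$ has a bounded inverse, which gives the bound for $\Phi_i$. Furthermore, Propositions \ref{p4.1} and \ref{p4.2} give $\cJ=\cJ_0+o(1)$ and
$$(\nabla\cJ)_i=-(I-2e_i\otimes e_i)\gamma_i''-w(d(\gamma_i))\nabla d(\gamma_i)+O(\delta M)=(\nabla\cJ_0)_i+O(\delta M).$$
We make the final choice of $\delta=\delta(N)$, so that the last error is at most $M/10$.

We claim that $P=\cJ-\cJ_0$ is $\frac M8$-Lipschitz on $\cN(M,r)$. Since $P=o(1)$, we need only consider pairs with $\|\gamma-\tilde\gamma\|_1=o(1)$. By interpolation they are also $o(1)$-close in $W^{1,\infty}$. Join them by the path
$$\gamma_i^t=(1-t)\gamma_i+t\tilde\gamma_i+C_\Omega\,t(1-t)|\gamma_i-\tilde\gamma_i|^2\nabla d(\gamma_i).$$
If $C_\Omega$ is large, then $d(\gamma_i^t)\geq\min(d(\gamma_i),d(\tilde\gamma_i))$ near $\p\Omega$. The last term and its first and second differences are $o(1)$. So the path stays in $\cN(2M,2r)$ and has length $(1+o(1))\|\gamma-\tilde\gamma\|_1$. This proves the claim. Extend $P$ with the same Lipschitz constant by McShane's formula, and truncate it. \qed

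\medskip
The next lemma shows that the extension creates no false critical point near $\cS$.

\begin{lem}\label{l5.2}
There is $r_1>0$ such that, for large $k$, every polygon with nonzero sides and
$${\rm dist}_1(\gamma)\leq2r_1,\quad\cJ_0(\gamma)\leq1,\quad\|\nabla\cJ_0(\gamma)\|_\infty\leq M/7$$
belongs to $\cN(M/2,r/2)$.
\end{lem}

\noindent{\bf Proof.} It suffices to consider a sequence of such polygons, with $k\to\infty$, which tends in $L^1$ to some $c\in\cS$. By \eqref{5.1}, $k|\pi_i-\pi_{i-1}|\leq3M$. If $|\pi_0|>3M$, then $\pi_i\cdot\pi_0>0$ for all $i$, which contradicts $\sum\gamma_i'=0$. So a subsequence of $\pi$ has a uniform limit $\pi_*$, which is continuous.

Recall that $\fl'$ is a decreasing bijection of $(0,\infty)$. On the open set $\{\pi_*\neq0\}$, $\gamma'$ therefore converges locally uniformly, necessarily to $c'$. Thus $|\pi_*|=1$ on this set, and either $|\pi_*|\equiv1$ or $\pi_*\equiv0$. In the second case $\min|\gamma_i'|\to\infty$, which contradicts $\cJ_0\leq1$. Hence $\gamma\to c$ in $W^{1,\infty}$.

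Let $i$ minimize $d(\gamma_i)$. By Taylor's formula,
$$k(\pi_i-\pi_{i-1})\cdot\nabla d(\gamma_i)\geq-C\|D^2d\|_\infty .$$
Either $w(d(\gamma_i))=o(1)$, or $\gamma_i$ is near $\p\Omega$ and $|\nabla d(\gamma_i)|=1$. In both cases \eqref{5.1} and the choice of $M$ give $w(d(\gamma_i))\leq M/6$. The same bound then holds at every vertex. By \eqref{5.1} again, $k|\pi_j-\pi_{j-1}|\leq M/3$ for all $j$. Since $\pi_j=|\gamma_j'|^{\sigma-2}\gamma_j'$, we get $|\gamma_j''|<M/2$. \qed

\begin{prop}\label{p5.3}
For all small $r_1>0$ and large $k$, $\cJ$ has a critical point $\gamma\in\cN(M/2,r/2)$ with ${\rm dist}_1(\gamma)\leq2r_1$.
\end{prop}

\noindent{\bf Proof.} Take $r_1$ so small that every $1$-Lipschitz loop at $L^1$ distance at most $2r_1$ from $\cS$ has length at least $\frac12$, and is close enough to $\cS$ for (G1) and (G2). Suppose that the assertion fails for a sequence $k\to\infty$. Put $\tilde\cJ=\cJ_0+P$.

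\smallskip
{\sl Step 1. A deformation.} There is $\eta_0\in(0,M/56)$ such that, for large $k$,
\begin{equation}\label{5.2}
\|\nabla\cJ(\gamma)\|_\infty>\eta_0\quad\mbox{if }\gamma\in\cN(M/2,r/2),\;\;|\cJ(\gamma)|\leq\eta_0,\;\;r_1\leq{\rm dist}_1(\gamma)\leq2r_1 .
\end{equation}
Otherwise Lemma \ref{l5.1} and Proposition \ref{p4.3} give a closed geodesic whose $L^1$ distance to $\cS$ lies in $[r_1,2r_1]$. Its length $L$ satisfies $\fl(L)=0$, so $L=1$. This contradicts (G1).

Let $0<\eta<\frac12\min(1,\eta_0,\eta_0r_1)$, and consider the compact set
$$\mathcal K=\{{\rm dist}_1\leq2r_1,\;|\tilde\cJ|\leq\eta\}.$$
Each $\gamma\in\mathcal K$ has a vector $Y$, $\|Y\|_1\leq1$, along which $\tilde\cJ$ decreases at a positive rate throughout a neighborhood of $\gamma$. If ${\rm dist}_1(\gamma)\geq r_1$, the rate is at least $\eta_0$. Indeed, if $\|\nabla\cJ_0\|_\infty>M/7$, this follows from the Lipschitz bound for $P$. If not, then $\tilde\cJ=\cJ$ near $\gamma$ by Lemma \ref{l5.2}, and we use \eqref{5.2} and the absence of critical points.

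The decrease condition is convex in $Y$, so a partition of unity gives a locally Lipschitz vector field near $\mathcal K$ with the same properties. An orbit which starts in $\{{\rm dist}_1\leq r_1,\;|\tilde\cJ|\leq\eta\}$ reaches the level $-\eta$ in finite time without leaving $\mathcal K$, since $2\eta<\eta_0r_1$. This time depends continuously on the starting point. We stop the orbit there, and we leave the set $\{\tilde\cJ\leq-\eta\}$ fixed.

\smallskip
{\sl Step 2. A test family.} Decrease $z_0$ and choose $\tau_*\in(0,1)$ such that $|c_z(s)-c_z(t)|\geq\frac12|s-t|$ for $|s-t|\leq\tau_*$. Let $\mathcal D$ be the convex set of pairs $(z,\tau)$ with
$$|z|\leq z_0,\quad0\leq\tau_i\leq\tau_*k\;\;(0\leq i<k),\quad\sum\tau_i=k .$$
For $(z,\tau)\in\mathcal D$, define the polygon $\gamma^{z,\tau}$ with vertices $c_z(\frac1k\sum_{j<i}\tau_j)$. It satisfies $\tau_i/2\leq|\gamma_i'|\leq L_z\tau_i$. By concavity,
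$$\tilde\cJ(\gamma^{z,\tau})\leq\min\Big\{\fl(L_z),\;\frac1k\sum\big(\fl(\tau_i)-\tau_i+1\big)\Big\}+o(1).$$
Both expressions in the braces are nonpositive. If $\tilde\cJ(\gamma^{z,\tau})\geq-\eta$, then $|z|$ and $\frac1k\sum|\tau_i-1|$ are small with $\eta$, and all $\tau_i$ are positive. Fix $\eta$, independently of $k$, so small that such a pair lies in the relative interior of $\mathcal D$ and has ${\rm dist}_1(\gamma^{z,\tau})\leq r_1$. Then Step 1 deforms the whole family into $\{\tilde\cJ\leq-\eta\}$, and it does not move the polygons with $(z,\tau)\in\p\mathcal D$.

\smallskip
{\sl Step 3. Linking.} For $x\in\R^k$, let $\Pi x$ be $x$ minus its mean. Put $\mathcal B(\gamma)=(\fb(\gamma),\Pi(|\gamma_i'|)_i)$, and consider on $\mathcal D$ the homotopy
$$(1-t)\,\mathcal B(\gamma^{z,\tau})+t\,(z,\Pi\tau),\qquad0\leq t\leq1 .$$
At a zero, the second component gives $\frac12\leq\tau_i\leq2$ for all $i$. So $|\gamma_i'|=L_z\tau_i(1+o(1))$, and hence $\tau_i=1+o(1)$. By (G3), the first component then gives $z=o(1)$. Thus there is no zero on $\p\mathcal D$, and $\mathcal B(\gamma^{z,\tau})$ has Brouwer degree one. At its zeros $\tilde\cJ=o(1)$.

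Consequently the deformed family contains a polygon $\hat\gamma$ with $\mathcal B(\hat\gamma)=0$ and $\tilde\cJ(\hat\gamma)\leq-\eta$. It must have been moved by the deformation, so $\hat\gamma\in\mathcal K$. All $|\hat\gamma_i'|$ have the same value $\ell$, and $\fl(\ell)\leq-\eta+o(1)$. Let $k\to\infty$. A subsequence tends to an $\ell$-Lipschitz loop $\hat c$, with $\frac12\leq\ell<1$, such that
$$\fb(\hat c)=0,\qquad\fl(\ell)+2M\int d_-(\hat c)\leq-\eta .$$
But (G2) gives $2M\int d_-(\hat c)\geq2(1-\ell^2)$, while $\fl(\ell)\geq-2(1-\ell)$. This is a contradiction. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.} Scale $c$ to length one and take $\cS$ from Lemma \ref{l2.2}. Let $\gamma$ be given by Proposition \ref{p5.3}. By Lemma \ref{l5.1}, $k\Psi(\gamma)$ is a critical point of $J$. By Proposition \ref{p3.3},
$$u_k(x)=\big(Nm\,\mu^{mp-N}k^2\big)^{\frac1{p-1}}v(kx)$$
solves \eqref{1.1}--\eqref{1.2}. Proposition \ref{p4.2} shows that $\int u_k^{p+1}$ is comparable to $k^{1-\sigma}$. Letting $r_1\to0$ slowly, we obtain the stated convergence from Proposition \ref{p4.3}.

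The construction works along every sequence $\Omega_k\to\Omega$, with $\cS$ still taken from $\Omega$. Hence there are $k_0$ and a neighborhood of $\Omega$ in which every domain has such a solution for each $k\geq k_0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.} By Proposition \ref{p2.1} and Canino's theorem, a dense set of non-contractible domains has a simple nondegenerate closed geodesic. The union of the neighborhoods given by Theorem \ref{t2} is the required open and dense set. \qed

\section{Further results}

In Section 5 nondegeneracy was used only through (G1)--(G3). These properties also hold for minimizers in a symmetry class.

\medskip
\noindent{\bf Proof of Theorem \ref{t3}.} Consider only loops with $\gamma(s+\frac12)=-\gamma(s)$. Let $\cS$ be the set of minimizers of $\int|\gamma'|^2$ among such loops in $\overline\Omega$. They exist, and they are nonconstant since $0\notin\overline\Omega$. We scale their length to one. They are locally shortest, so they are closed geodesics, and $\cS$ is compact in $C^1$. They are also simple. Indeed, suppose that $c(s)=c(t)$ with $0<t-s\leq\frac12$. Then $t-s<\frac12$, and removing $[s,t]$ and $[s+\frac12,t+\frac12]$ gives a shorter loop of the same class.

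Within this class, (G1) and (G3) hold trivially with $n=0$. The nearest point retraction onto $\overline\Omega$ is odd and multiplies speeds by at most $1+C_\Omega d_-$. This gives (G2).

Take $k$ even. The functionals $\cJ$ and $\cJ_0$ are invariant under $(\gamma_i)\mapsto(-\gamma_{i+k/2})$, so their gradients at a symmetric polygon are symmetric. Section 5 therefore applies in the subspace of symmetric polygons, with $\tau_{i+k/2}=\tau_i$. We conclude as for Theorem \ref{t2}. \qed

\begin{rem}
Theorem \ref{t3} applies outside every ellipsoid. For the ball it complements \cite{GHY}. There is no positive solution at all for $p\leq p_s$, whereas for $N\geq5$ and each $p$ slightly above $p_s$ there are infinitely many non radial fast decay solutions with distinct energies.
\end{rem}

\begin{rem}
The assumption $N\geq5$ enters already in Lemma \ref{l3.2}. Away from a long chain the linearized potential decays like ${\rm dist}^{-4(N-3)/(N-2)}$, which is faster than ${\rm dist}^{-2}$ exactly when $N\geq5$. Our results do not decide whether the word ``generic'' can be removed. For that one would have to treat closed geodesics which meet themselves, where two parts of the chain interact strongly.
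\end{rem}

\end{document}
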